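# Deterministic factorization of sparse polynomials via sparse logarithmic derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that completely factors sparse multivariate integer polynomials with polynomially bounded degrees and coefficients. It runs in polynomial time on squarefree inputs and in quasipolynomial time on all inputs, and it decides irreducibility in polynomial time. The best previous bound for these tasks was subexponential. For arbitrary integer coefficients and bounded individual degree, we give a polynomial-time complete factorization algorithm, where the best previous bound was quasipolynomial. We also prove the polynomial factor-sparsity conjecture for bounded individual degree when the coefficients are polynomially bounded integers.

## 1. Introduction

Throughout, $f\in\mathbb Z[x_1,\dots,x_n]$ has $s\ge2$ terms and degree at most $d$ in each variable. We write $\#g$ for the number of terms of $g$, and $\|g\|$ for the Euclidean norm of its coefficient vector. If $g$ has integer coefficients, then $\#g\le\|g\|^2$. Factorization is over $\mathbb Q$.

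As usual, running times may be polynomial in $d$; with degrees in binary, irreducibility is coNP-hard [7]. Factors can have superpolynomially many terms [12], so we output them as arithmetic circuits.

### Previous results

Von zur Gathen and Kaltofen [12] gave a randomized sparse factoring algorithm in 1985. They noted that no efficient deterministic method was known even for checking its output. Deterministic polynomial-time factorization has remained open, although identity testing for sparse polynomials is easy [14].

*General sparse polynomials.* The best deterministic factoring algorithms take subexponential time [3, 4]. Factors of constant total degree can be found in quasipolynomial time [10, 15], using the divisibility test of Forbes [11]. For factors of constant individual degree, Bhattacharjee, Kothary, Rai and Saraf [6] compute in quasipolynomial time a list that may include non-factors. We know of no better bounds for coefficients $\pm1$.

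*Bounded individual degree.* Polynomial time was known for $d\le2$ [18, 19]. Bhargava, Saraf and Volkovich [2] proved that factors have at most $s^{O(d^2\log n)}$ terms and conjectured the bound $s^{\mathrm{poly}(d)}$. They also gave a quasipolynomial algorithm. The best running time for complete factorization is $\mathrm{poly}(n,s^{d^2\log n})$, due to Chuyoon and Shpilka [8]. For constant $d$, polynomial time was known for finding the sparse divisors [8], for factoring products of sparse irreducibles [9], and for producing a list of circuits that contains the factors together with spurious candidates [6].

### New results

**Theorem 1.** Let $e$ be the largest multiplicity of a non-monomial irreducible factor of $f$. A deterministic algorithm, which is not given $e$, outputs circuits for exactly the irreducible factors of $f$, with their multiplicities, in time
$$N=(nsd)^{O(\min\{e,\log s\})}\,\|f\|^{O(1)}.$$
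Given $\sigma$, it lists in expanded form exactly those irreducible factors with at most $\sigma$ terms, in time $\mathrm{poly}(N,\sigma)$.

For every $f$, irreducibility and squarefreeness can be decided deterministically in time $\mathrm{poly}(n,d,\|f\|)$.

**Theorem 2.** If the coefficients of $f$ have at most $\beta$ bits, a deterministic algorithm outputs circuits for exactly the irreducible factors of $f$, with their multiplicities, in time $\mathrm{poly}(n,\beta,s^{d^2})$.

**Theorem 3.** If $g$ divides $f$ in $\mathbb Z[x]$ and has individual degree at most $\delta$, then
$$\|g\|\le s^{\delta}\|f\|,\qquad \#g\le s^{2\delta}\|f\|^2 .$$

Theorem 2 settles polynomial-time factorization over $\mathbb Q$ for bounded individual degree, with circuit output. Theorems 1 and 3 depend polynomially on the *magnitude* of the coefficients, not on their bit length. We do not resolve the case of unbounded degree with exponentially large coefficients, nor the general factor-sparsity question.

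### Method

Our starting point is the scheme of Bhattacharjee, Kumar, Rai, Ramanathan, Saptharishi and Saraf [5]. They identify factors through logarithmic derivatives, and refine a candidate by counterexamples until none remains. Their counterexamples come from an identity-testing oracle for constant-depth circuits.

We remove the oracle. Even when a factor $h$ is dense, the polynomial $f\,\partial h/h$ has small norm and is therefore sparse. The same holds for spurious factors of monomial restrictions of $f$. Sparsity can thus serve as a bounded potential function in a search over restrictions.

Univariate bounds for $fh'/h$ are familiar from [1], and norm bounds were applied to sparse division in [16]. Theorem 3 uses the halving recursion of [6]. Theorem 2 uses the closed-form criterion of Ruppert [17].

## 2. Four lemmas and the proof of Theorem 3

A prime denotes $\partial/\partial y$.

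**Lemma 4.** Let $F\in\mathbb Z[z_1^{\pm1},\dots,z_m^{\pm1}][y]$ have $y$-degree at most $D$. Suppose $H_1\cdots H_k$ divides $F$ over $\mathbb Q$, with repetitions allowed. Then $F\prod_i H_i'/H_i$ has integer coefficients and norm at most $D^{2k}\|F\|$. In particular, it has at most $D^{4k}\|F\|^2$ terms.

*Proof.* Since $H_2\cdots H_k$ divides $FH_1'/H_1$, it suffices to treat one factor $H$. Scale $H$ to be primitive. Gauss's lemma then gives integrality.

Let $p\in\mathbb C[y]$ have degree at most $D$, and let $p(\rho)=0$. With brackets denoting truncation to the indicated degrees,
$$\frac{p}{y-\rho}=\sum_{i=1}^{D}\rho^{i-1}[y^{-i}p]_{\ge0}\quad(|\rho|\le1),\qquad
\frac{p}{y-\rho}=-\sum_{i=0}^{D-1}\rho^{-i-1}[y^ip]_{<D}\quad(|\rho|>1).$$
Thus $\|p/(y-\rho)\|\le D\|p\|$. Summing over the roots of a divisor $h$ gives $\|ph'/h\|\le D^2\|p\|$.

Apply this with $z$ fixed on the unit torus, square, and integrate over $z$. Parseval's identity gives the claim. ∎

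**Lemma 5** (cf. [14]). Let $p>\max\{2\Delta,nM^2\}$ be prime. For every set of at most $M$ integer points in $[-\Delta,\Delta]^n$, one of the vectors
$$v=(k^{i-1}\bmod p)_{i=1}^n,\qquad 0\le k<p,$$
*separates* the set, meaning that $\alpha\mapsto v\cdot\alpha$ is injective on it.

*Proof.* Each pair of points gives a nonzero polynomial in $k$ modulo $p$, of degree less than $n$. Together these polynomials have fewer than $p$ roots. ∎

The next lemma extends Hajós's bound on root multiplicities.

**Lemma 6.** Let $g\ne0$ and $h$ be Laurent polynomials over $\mathbb Q$ with $h^e\mid g$. If the Newton polytope of $h$ has dimension $k$, then $\#g\ge\binom{e+k}{k}$.

*Proof.* Induct on $e+k$. The cases $e=0$ and $k=0$ are trivial. Choose an integer weight $u$ that is maximized on a facet of the Newton polytope of $h$. Let $g^u,h^u$ be the parts of greatest weight, and let $m$ be the weight of $g^u$.

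Since $(h^u)^e\mid g^u$, we have $\#g^u\ge\binom{e+k-1}{k-1}$.

The polynomial $(\sum_i u_ix_i\partial_i-m)g$ has exactly the remaining monomials of $g$. It is nonzero, because $u$ is not constant on the exponents of $h$, and hence not on those of $g$. It is divisible by $h^{e-1}$, so it has at least $\binom{e+k-1}{k}$ terms. Add the two bounds. ∎

**Lemma 7.** Let $g,h\in\mathbb C[x]$ be nonzero, with $\deg_{x_i}g\le\delta$. Let $h^*$ be the part of $h$ of highest, or of lowest, degree in $x_i$. Then $\|gh^*\|\le2^\delta\|gh\|$.

*Proof.* In one variable, the standard inequalities for the Mahler measure $\mathsf M$ give
$$\|gh^*\|\le 2^\delta\,\mathsf M(g)\,\mathsf M(h)=2^\delta\,\mathsf M(gh)\le2^\delta\|gh\|.$$
Apply this at almost every point of the unit torus in the other variables, and use Parseval's identity. ∎

*Proof of Theorem 3.* Write $f=gh$. If a polynomial has at least two terms, then its highest or lowest part in some variable has at most half as many terms. At most $\log_2s$ such operations therefore reduce $f$ to one term.

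These operations are multiplicative, so the same sequence reduces $h$ to one term $h_0$, whose coefficient is a nonzero integer. Applying Lemma 7 at each step, with $g$ unchanged, gives
$$\|g\|\le\|gh_0\|\le2^{\delta\log_2s}\|f\|.\qquad∎$$

## 3. The algorithm for Theorem 1

### 3.1 Normalization

Remove the monomial factor of $f$. By Lemma 5, find a vector $a$ with polynomially bounded entries that separates the exponents of $f$. Put $A=\mathbb Q[x_1^{\pm1},\dots,x_n^{\pm1}]$.

Divide $f(x_1y^{a_1},\dots,x_ny^{a_n})$ by a monomial to obtain
$$F=cy^D+\cdots\in A[y],\qquad c\in\mathbb Z\setminus\{0\},\qquad y\nmid F.$$
Here $s-1\le D\le\mathrm{poly}(n,s,d)$. Each power of $y$ occurs in at most one term of $F$.

The substitution is an automorphism of the Laurent polynomial ring in $x,y$. The monic irreducible factors $B$ of $F$ therefore correspond to the irreducible factors $h$ of $f$, with the same multiplicities. Up to a scalar and a monomial, $B=h(x_1y^{a_1},\dots,x_ny^{a_n})$. The $x$-exponents of $F$ and of its monic divisors lie in $[-d,d]^n$.

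From now on, "monic", "squarefree" and "coprime" refer to polynomials in $y$ over the field of fractions of the coefficient ring. By Gauss's lemma, all monic divisors considered below have Laurent polynomial coefficients. Let $\nu(G)$ be the number of distinct $y$-roots of $G$.

For $w,v\in\mathbb Z^n$, define the restrictions
$$G_w=G(z^{w_1},\dots,z^{w_n},y),\qquad G_{w,v}=G(z^{w_1}t^{v_1},\dots,z^{w_n}t^{v_n},y).$$
No two terms of $F$ merge under these maps. Every restriction of $F$ thus has norm $\|f\|$ and $y$-degree $D$. **The bounds of Lemma 4 are therefore independent of $w$ and $v$.**

### 3.2 Test directions

Fix an integer $1\le\mu\le\log_2s$, and put
$$T=(9nDd)^{8\mu+8}\|f\|^2.$$
Let $\mathcal K$ be the family from Lemma 5 with $M=3T^2$, $\Delta=T$ and a prime $p=T^{O(1)}$.

Consider each subspace $\Lambda\subseteq\mathbb Q^n$ spanned by at most $\mu$ differences of exponents of $f$. Cramer's rule gives an integer $n\times n$ matrix $M_\Lambda$ with kernel $\Lambda$ and entries of absolute value at most $\mu!\,d^\mu$.

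The test set $\mathcal V$ consists of the unit vectors $\varepsilon_i$, the vectors of $\mathcal K$, and all vectors
$$8nDdp\cdot M_\Lambda^{\mathsf T}\kappa+\kappa',\qquad \kappa,\kappa'\in\mathcal K.\tag{1}$$
Its size and entries are bounded by $T^{O(1)}$. The vectors (1) are needed only for factors of high multiplicity.

### 3.3 States and moves

A *state* is a vector $w$ together with a decomposition
$$F_w=c\prod_{j=1}^rH_j^{e_j},$$
where the $H_j$ are monic, nonconstant, squarefree and pairwise coprime. Put $Q_j=F_wH_j'/H_j$. The *score* of the state is
$$\Big(\nu(F_w),\ -r,\ \sum_j\#Q_j\Big),$$
ordered lexicographically. The initial state has $w=0$ and uses the irreducible factorization of $F_0$.

To *move in direction $v$*, first factor $F_{w,v}$ into irreducibles. Then form a decomposition $F_{w,v}=c\prod_{j=1}^{\tilde r}\tilde H_j^{\tilde e_j}$ as follows.

**(a)** If $\nu(F_{w,v})>\nu(F_w)$, use the irreducible factorization.

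**(b)** Otherwise $\nu(F_{w,v})=\nu(F_w)$. The distinct irreducible factors $G$ of $F_{w,v}$ then remain squarefree and pairwise coprime at $t=1$. Join $G$ to $H_j$ whenever $G|_{t=1}$ and $H_j$ have a common factor. Adjacent vertices of this bipartite graph have equal multiplicities, and no vertex is isolated. For each connected component, take the product of its $G$'s. At $t=1$, this equals the product of its $H_j$'s.

In either case, put $\tilde Q_j=F_{w,v}\tilde H_j'/\tilde H_j$. Choose the least integer $b\ge0$ such that the substitution $t=z^b$ keeps the discriminant of $\prod_j\tilde H_j$ nonzero and merges no two terms of any $\tilde Q_j$.

The new state has vector $w+bv$ and polynomials $\tilde H_j(z,z^b,y)$. Its score is
$$\Big(\nu(F_{w,v}),\ -\tilde r,\ \sum_j\#\tilde Q_j\Big).$$

**The search.** While some direction in $\mathcal V$ increases the score, make that move.

**Lemma 8.** The search takes time $T^{O(1)}$.

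*Proof.* By Lemma 4, every $Q_j$ and $\tilde Q_j$ has at most $T$ terms. Hence there are at most $D^3T$ possible scores.

The $t$-exponents of the discriminant lie in an interval of length at most $4Dd\|v\|_1$, so it excludes at most that many values of $b$. Each pair of terms of a $\tilde Q_j$ excludes at most one value. Thus
$$b\le4Dd\|v\|_1+DT^2,$$
independently of $w$. All entries of $w$ therefore remain bounded by $T^{O(1)}$.

Each move involves polynomials in three variables, of degree and bit size $T^{O(1)}$. Such polynomials can be factored over $\mathbb Q$ in deterministic polynomial time [13]. ∎

**Lemma 9.** In every state reached, if $\nu(F_w)=\nu(F)$, then each $H_j$ divides $B_w$ for some irreducible factor $B$ of $F$.

*Proof.* Initially and after a move of type (a), the conclusion holds because an irreducible factor of a restriction of $F$ divides the restriction of some $B$.

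A move of type (b) preserves $\nu(F_w)$. If this number equals $\nu(F)$, the polynomials $B_w$ are pairwise coprime. Label each vertex of the graph by the factor $B$ whose restriction it divides, using induction for the $H_j$. Adjacent vertices have the same label. Hence each $\tilde H_j$ divides a single $B_{w,v}$, and we may substitute $t=z^b$. ∎

## 4. The final state gives the true factorization

Fix the state at which the search stops. No direction increases $\nu$, merges blocks, or increases the number of terms. For every $v\in\mathcal V$, we therefore have
$$F_{w,v}=c\prod_jH_{j,v}^{e_j},\qquad H_{j,v}|_{t=1}=H_j.\tag{2}$$
Put $Q_{j,v}=F_{w,v}H_{j,v}'/H_{j,v}$. It specializes to $Q_j$ at $t=1$, so $\#Q_{j,v}\ge\#Q_j$. Since the total does not increase, equality holds for every $j$.

### 4.1 Lifting the logarithmic derivatives

Call an element of $A[y]$ *confined* if its $y$-degree is at most $D$ and, for each $i$, its $x_i$-exponents lie between the least and greatest $x_i$-exponents of $F$.

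**Lemma 10.** There are confined, efficiently computable polynomials $P_j\in A[y]$ with $\#P_j\le T$ such that $(P_j)_{w,v}=Q_{j,v}$ for all $v\in\mathcal V$.

*Proof.* Write $Q_j=\sum_m c_mz^{\alpha_m}y^{\beta_m}$, with distinct monomials and nonzero coefficients. Equality of the term counts forces
$$Q_{j,v}=\sum_m c_mz^{\alpha_m}y^{\beta_m}t^{\gamma_m(v)}\tag{3}$$
for integers $\gamma_m(v)$. Equations (2) and (3) also hold for $v=w$, with $H_{j,w}=H_j(zt,y)$ and $\gamma_m(w)=\alpha_m$.

Let $U_{j,v}=\partial_tH_{j,v}|_{t=1}$. Its $y$-degree is less than that of $H_j$. Logarithmic differentiation of (2) gives
$$\sum_i v_i\frac{(x_i\partial_iF)_w}{F_w}=\sum_j e_j\frac{U_{j,v}}{H_j}.$$
By uniqueness of partial fractions, $U_{j,v}=\sum_iv_iU_{j,\varepsilon_i}$.

By the product rule, $\partial_tQ_{j,v}|_{t=1}$ is then linear in $v$ as well. Comparing coefficients in (3) gives
$$\gamma_m(v)=v\cdot\gamma_m,\qquad\text{where }\gamma_m=(\gamma_m(\varepsilon_1),\dots,\gamma_m(\varepsilon_n)).$$
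In particular, $\alpha_m=w\cdot\gamma_m$. Thus $P_j=\sum_mc_mx^{\gamma_m}y^{\beta_m}$ has the required restrictions.

Finally, $Q_{j,\varepsilon_i}=(F_{w,\varepsilon_i}/H_{j,\varepsilon_i})H_{j,\varepsilon_i}'$ has its $t$-exponents within the range of those of $F_{w,\varepsilon_i}$. This proves confinement. ∎

Let $R_j=P_j/F$, and let $B_j$ be its monic denominator in lowest terms. Then $B_j\mid F$, and $R_jB_j=P_j/(F/B_j)$ lies in $A[y]$. The restriction $(R_j)_w=H_j'/H_j$ is in lowest terms, so
$$H_j\mid(B_j)_w.\tag{4}$$

### 4.2 Lifting divisibility

Put $m_j=\min\{e_j,\mu+1\}$.

**Lemma 11.** We have $B_j^{m_j}\mid F$ for all $j$, and $B_j^{m_j}B_l^{m_l}\mid F$ for all $j\ne l$.

*Proof.* We show by induction that $FR_j^{\lambda}R_l^{\lambda'}$ is a confined polynomial with at most $T$ terms, for $0\le\lambda\le m_j$ and $0\le\lambda'\le m_l$. If $r=1$, omit $R_l$.

An induction step divides a polynomial $G$ by $F$, where $G$ is the preceding polynomial times $P_j$ or $P_l$. Thus $\#G\le T^2$. For every $v\in\mathcal K$, set $z=1$ in (2) and in Lemma 10. Lemma 4 then shows that $G_v/F_v$ is a polynomial with at most $D^{8\mu+8}\|f\|^2\le T$ terms.

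Divide with remainder in $A[y]$:
$$G=FU+W,\qquad \deg_yW<D.$$
This commutes with restrictions, because $F$ has constant leading coefficient. Hence $\#U_v\le T$ and $W_v=0$ for all $v\in\mathcal K$. All exponents occurring in the division have absolute value at most $(D+3)d\le T$.

Let $U_{\ge k}$ be the part of $U$ of $y$-degree at least $k$. We prove $\#U_{\ge k}\le T$ by descending induction on $k$.

Suppose $\#U_{\ge k+1}\le T$. Each $y$-coefficient of $F$ has at most one term, so long division shows that the coefficient of $y^k$ in $U$ has at most $T^2+T$ terms. Thus $\#U_{\ge k}\le3T^2$, and some $v\in\mathcal K$ separates its $x$-exponents. For this $v$,
$$\#U_{\ge k}=\#(U_{\ge k})_v\le\#U_v\le T.$$

It follows that $\#U\le T$ and $\#W\le T^2+sT\le2T^2$. Since $W_v=0$ for all $v\in\mathcal K$, we get $W=0$. The quotient $U$ is confined, because least and greatest exponents add under multiplication. This completes the induction.

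Taking $\lambda'=0$ gives $B_j^{m_j}\mid F$, and likewise for $l$. An irreducible polynomial dividing both $B_j$ and $B_l$ divides neither reduced numerator. Its pole orders in $R_j^{m_j}$ and $R_l^{m_l}$ therefore add, which proves the second assertion. ∎

In particular:

> **(★)** If some $e_j>\mu$, then $F$ has an irreducible factor of multiplicity greater than $\mu$.

### 4.3 High multiplicities

**Lemma 12.** Let $\mu=\lfloor\log_2s\rfloor$, and let $B$ be a monic irreducible factor of $F$ of multiplicity $m>\mu$. If $B\mid B_j$, then $B^2\nmid B_j$, $m=e_j$, and every root of $B_w$ is a root of $H_j$.

*Proof.* Let $h$ be the corresponding factor of $f$, and let $\Lambda$ be the direction space of its Newton polytope. Since $\binom{2\mu+2}{\mu+1}\ge2^{\mu+1}>s$, Lemma 6 gives $\dim\Lambda\le\mu$.

The Newton polytope of $h$ is a Minkowski summand of that of $f$, so each of its edges is parallel to an edge of the latter. Hence $\Lambda$ is one of the subspaces of Section 3.2. All $x$-exponents of $B$ lie in $\Gamma=\Lambda\cap\mathbb Z^n$.

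Let $k$ be the multiplicity of $B$ in $P_j$. Put
$$G=(\partial_y^mF)(\partial_y^kP_j),\qquad E=\prod_{B(\rho)=0}G(x,\rho)\in A.$$
In characteristic zero $G$ is coprime to $B$, so the resultant $E$ is nonzero. We have $\#G\le T^2$. The $x$-exponents of $G$ lie in $[-2d,2d]^n$, and those of $E$ lie in $[-4Dd,4Dd]^n$.

We claim that $E_v\ne0$ for some $v\in\mathcal V$. Choose $\kappa\in\mathcal K$ separating the images under $M_\Lambda$ of the $x$-exponents of $G$. These images lie in $[-T,T]^n$. The weight $u=M_\Lambda^{\mathsf T}\kappa$ vanishes on $\Gamma$ and distinguishes the $\Gamma$-cosets occurring in $G$.

Write $\mathbb Z^n=\Gamma\oplus\Gamma'$, and let $K$ be an algebraic closure of $\mathbb Q(x^\Gamma)$. All roots $\rho$ of $B$ lie in $K$. Each $G(x,\rho)\in K[x^{\Gamma'}]$ has a unique term of greatest $u$-weight, and so does their product.

Consequently, the part of $E$ of greatest $u$-weight is supported on one $\Gamma$-coset. It has at most $(8Dd+1)^\mu\le T$ terms. Choose $\kappa'\in\mathcal K$ separating their exponents. The weights under $\kappa'$ of any two exponents of $E$ differ by less than $8nDdp$. The vector $v$ in (1) therefore has a unique maximizer among the exponents of $E$. This proves the claim.

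For this $v$, also $E_{w,v}\ne0$. Every root of $B_{w,v}$ thus has multiplicity exactly $m$ in $F_{w,v}$ and exactly $k$ in $(P_j)_{w,v}$. Since $B\mid B_j$, we have $k<m$.

But $(R_j)_{w,v}=H_{j,v}'/H_{j,v}$ has only simple poles, located at the roots of $H_{j,v}$. Hence $m-k=1$, which means $B^2\nmid B_j$. Also, every root of $B_{w,v}$ is a root of $H_{j,v}$, so (2) gives $m=e_j$. Finally, $B_{w,v}$ divides a power of $H_{j,v}$; now set $t=1$. ∎

### 4.4 Correctness

**Proposition 13.** Suppose that all $e_j\le\mu$, or that $\mu=\lfloor\log_2s\rfloor$. Then $F=c\prod_jB_j^{e_j}$ is the irreducible factorization of $F$. Moreover, $(B_j)_{w,v}=H_{j,v}$ for $v\in\mathcal V$, and $P_j=FB_j'/B_j$.

*Proof.* We first show that
$$B_j^{e_j}\mid F,\qquad B_j^{e_j}B_l^{e_l}\mid F\quad(j\ne l).\tag{5}$$
If the multiplicities involved are at most $\mu$, this is Lemma 11.

Suppose $e_j>\mu$. By Lemma 11, every irreducible factor of $B_j$ has multiplicity greater than $\mu$ in $F$. Lemma 12 then gives $B_j^{e_j}\mid F$. It also shows that $B_j$ is coprime to every other $B_l$, since a common factor would give a common root of $H_j$ and $H_l$. This proves (5) in all cases.

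Restricting (5) and using (4), we get $(B_j)_w^{e_j}H_l^{e_l}\mid F_w$ for $l\ne j$. So $(B_j)_w$ is coprime to each such $H_l$. Therefore $(B_j)_w^{e_j}\mid H_j^{e_j}$, and (4) gives $(B_j)_w=H_j$.

The $B_j$ are thus squarefree and pairwise coprime. Comparing degrees gives $F=c\prod_jB_j^{e_j}$, so $\nu(F)=\nu(F_w)$.

By Lemma 9, $H_j\mid B_w$ for some irreducible factor $B$ of $F$. This $B$ divides some $B_l$, and coprimality of the $H$'s forces $l=j$. Comparing degrees gives $B=B_j$.

For $l\ne j$, the monic polynomials $(B_j)_{w,v}$ and $H_{l,v}$ are coprime, since they are coprime at $t=1$. Equation (2) now gives $(B_j)_{w,v}=H_{j,v}$.

Finally, $P_j-FB_j'/B_j$ has at most $2T$ terms by Lemma 4. It vanishes under restriction by every $v\in\mathcal K$, so it is zero. ∎

## 5. Proof of Theorem 1 and consequences

Run the search for $\mu=1,2,\dots$, stopping as soon as Proposition 13 applies. By (★), this happens for some $\mu\le\min\{e,\log_2s\}$. Lemma 8 gives the stated running time.

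To decide irreducibility or squarefreeness, run only $\mu=1$. Either Proposition 13 applies, or (★) certifies a repeated factor. Since $s\le\|f\|^2$, this takes time $\mathrm{poly}(n,d,\|f\|)$.

It remains to recover the factors. Fix $j$, put $m=\deg H_j$, and write
$$B_j=\sum_l b_ly^{m-l},\qquad F=\sum_i\phi_iy^{D-i},\qquad P_j=\sum_i\pi_iy^{D-1-i}.$$
Here $b_0=1$, $\phi_0=c$ and $\pi_0=mc$. The identity $FB_j'=P_jB_j$ gives
$$kc\,b_k=\sum_{l<k}\big((m-l)\phi_{k-l}-\pi_{k-l}\big)b_l,\qquad 1\le k\le m.\tag{6}$$
This is a circuit in the $x_i^{\pm1}$ for $B_j(x,1)$, which is the desired factor of $f$ up to a scalar and a monomial.

To find that monomial, note that the least $x_i$-exponent of $B_j$ equals the least $t$-exponent of $H_{j,\varepsilon_i}$. Indeed, restriction can only increase these least exponents, while their sum weighted by the $e_j$ is unchanged, because no terms of $F$ cancel.

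Multiply by the appropriate monomial. Remove the inverses $x_i^{-1}$ by expanding in powers of the $x_i-1$ up to total degree $nd$. This yields a division-free circuit of polynomial size.

For expanded output, evaluate (6) in sparse representation. Abandon the factor once more than $\sigma$ terms have appeared among the $b_k$. The terms of $B_j$ correspond bijectively to those of the factor, and Theorem 3 bounds their bit size. This takes time $\mathrm{poly}(N,\sigma)$. ∎

**Corollary 14.**

1. Let $f_1,\dots,f_k,g_1,\dots,g_k$ be nonzero integer polynomials, each with at most $s$ terms, individual degree at most $d$ and norm at most $C$. One can deterministically decide whether $\prod g_i$ divides or equals $\prod f_i$, and compute a circuit for their gcd, in time $(nksd)^{O(\log s)}C^{O(1)}$. If each input polynomial is squarefree, the time is $\mathrm{poly}(n,k,d,C)$.
2. Given $f$, nonconstant sparse polynomials $g_i$ and positive integers $a_i$, one can deterministically test $f=\prod g_i^{a_i}$ in time polynomial in $n$, $d$, $\|f\|$ and the input length.

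*Proof.* For part 1, factor all inputs using a common vector $a$ in Section 3.1. Two monic factors $B\mid F$ and $\hat B\mid\hat F$ are equal exactly when $P\hat F=\hat PF$, where $P=FB'/B$ and $\hat P=\hat F\hat B'/\hat B$. This identity can be checked by expansion. Now compare multiplicities, monomial factors and leading coefficients.

For part 2, compute each $Q_{ik}=f\,\partial_kg_i/g_i$ by long division in a monomial order. Reject as soon as a division fails, or a partial quotient violates the integrality or norm bound of Lemma 4. The identities $\sum_ia_iQ_{ik}=\partial_kf$ hold for all $k$ exactly when $f/\prod g_i^{a_i}$ is constant. Check them, and then compare leading coefficients. ∎

Part 2 answers the verification question of [12] for polynomially bounded coefficients.

## 6. Proof of Theorem 2

We may assume that $n\ge2$ and that $f$ involves every variable. Write $\mathrm{lc}_j$ for the leading coefficient in $x_j$.

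We use one classical fact (see [17]). Over an algebraically closed field of characteristic zero, every closed rational 1-form in two variables can be written as
$$\sum_g c_g\,\frac{dg}{g}+dR,\tag{7}$$
with distinct irreducible polynomials $g$, constants $c_g$ and a rational function $R$.

### 6.1 A base point

Consider the following $O(n^2)$ polynomial matrices:

- the $1\times1$ matrices $f$ and $\mathrm{lc}_j(f)$;
- for each $j$, the Sylvester matrix of $f$ and $\partial_jf$ with respect to $x_j$;
- for each $i\ne j$, the matrix $M_{ij}$ of the linear map
$$(U,V)\longmapsto f^2\big(\partial_j(U/f)-\partial_i(V/f)\big),$$
where $U,V$ are polynomials in $x_i,x_j$ of individual degree at most $d$.

The entries of each matrix are linear combinations of a fixed set of at most $s$ monomials. Every minor has order at most $2(d+1)^2$, and hence has $s^{O(d^2)}$ terms.

Fix one largest nonzero minor of each matrix, and apply Lemma 5 to the union of their supports. Among $\mathrm{poly}(n,s^{d^2})$ explicit integer points $(b^{v_1},\dots,b^{v_n})$, one makes all these minors nonzero. Choose a point $\alpha$ in this list that maximizes the sum of the ranks. **Every matrix then has its generic rank at $\alpha$.**

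Let $\ell_j$ be the line through $\alpha$ in direction $x_j$. Let $\Pi_{ij}$ be the plane spanned by $\ell_i$ and $\ell_j$.

Restriction to $\ell_j$ preserves both the $x_j$-degree of $f$ and its number of distinct roots. By Hensel's lemma, the distinct roots of $f$ in $x_j$ are power series around $\alpha$ in the other variables, with distinct constant terms. Call them *$j$-roots*.

### 6.2 The recombination graph

The vertices are the pairs $(j,q)$, where $q$ is a monic irreducible factor of $f|_{\ell_j}$ over $\mathbb Q$. Each $j$-root belongs to the vertex whose polynomial vanishes at its constant term. Each vertex belongs to a unique irreducible factor of $f$, since these factors have pairwise coprime restrictions to $\ell_j$.

For every $i\ne j$, factor $f|_{\Pi_{ij}}$ over $\mathbb Q$. For each irreducible factor $G$, form a clique on the vertices $(k,q)$ with $k\in\{i,j\}$ and $q\mid G|_{\ell_k}$.

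**Proposition 15.** The connected components are exactly the vertex sets of the irreducible factors of $f$.

*Proof.* Each $G$ divides the restriction of one irreducible factor of $f$. So edges never join vertices belonging to different factors.

Fix $i\ne j$. Let $\mathcal O=\mathbb C[[x_k-\alpha_k:k\ne i,j]]$, and let $L$ be an algebraic closure of its field of fractions. Every $i$-root or $j$-root lies on a unique irreducible factor of $f$ in $L[x_i,x_j]$.

*Claim. Two such roots lying on the same factor $g$ have equal or adjacent vertices.*

Choose an irreducible factor $G$ of $f|_{\Pi_{ij}}$ whose clique contains the vertex of the first root. Then
$$(U_0,V_0)=f|_{\Pi_{ij}}\cdot(\partial_iG/G,\ \partial_jG/G)$$
lies in $\ker M_{ij}(\alpha)$. Since the rank is preserved at $\alpha$, Cramer's rule lifts it to $(U,V)\in\ker M_{ij}$ with coefficients in $\mathcal O$.

The form $(U\,dx_i+V\,dx_j)/f$ is closed. By (7), the residue of $V/f$ at any $j$-root on $g$, and the residue of $U/f$ at any $i$-root on $g$, equal the same constant $c_g\in L$.

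The leading coefficients of $f$, and the differences of distinct roots in a given variable, are units at $\alpha$. These residues are therefore power series around $\alpha$, and taking them commutes with evaluation at $\alpha$. In particular, $c_g\in\mathcal O$.

For either root, $c_g(\alpha)$ is thus the residue, at its constant term, of the logarithmic derivative of $G$ along the corresponding line. This residue is nonzero exactly when the root's vertex lies in the clique of $G$. It is nonzero for the first root, and hence for the second. This proves the claim.

Now let $\mathcal C$ be a component belonging to the irreducible factor $h$. Put
$$\Phi_j=\prod_{\varphi\text{ a }j\text{-root in }\mathcal C}(x_j-\varphi).$$
For each $i\ne j$, the claim shows that $\Phi_j=g_{\mathcal C}/\mathrm{lc}_j(g_{\mathcal C})$ for some divisor $g_{\mathcal C}$ of $f$ in $L[x_i,x_j]$. Therefore
$$\mathrm{lc}_j(f)\,\Phi_j=\mathrm{lc}_j(f/g_{\mathcal C})\,g_{\mathcal C}$$
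has degree at most $d$ in $x_i$.

This holds for every $i\ne j$, so the power series $\mathrm{lc}_j(f)\Phi_j$ is a polynomial. Its coefficients are rational by uniqueness of Hensel lifting, since $\Phi_j|_{\ell_j}$ has rational coefficients. Thus $\Phi_j$ divides $h$ over $\mathbb Q(x_k:k\ne j)$, and it equals either $1$ or $h/\mathrm{lc}_j(h)$. So if $\mathcal C$ contains one vertex of $h$ with index $j$, it contains all of them.

Finally, suppose $h$ involves both $x_i$ and $x_j$. It is irreducible in $\mathbb Q(x_k:k\ne i,j)[x_i,x_j]$. Its irreducible factors over $L$ are conjugate, so each involves both variables and carries both an $i$-root and a $j$-root. The claim connects their vertices. Hence $\mathcal C$ contains all vertices of $h$. ∎

### 6.3 Output

Fix a component $\mathcal C$, with factor $h$. The multiplicity $m$ of $h$ in $f$ equals that of $q$ in $f|_{\ell_j}$, for any $(j,q)\in\mathcal C$.

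For each $j$, we know $\Phi_j|_{\ell_j}=\prod_{(j,q)\in\mathcal C}q$. Its $m$-th power is coprime to the complementary factor of $f|_{\ell_j}$. Standard Hensel lifting of the monic polynomial $f/\mathrm{lc}_j(f)$ therefore gives circuits of size $\mathrm{poly}(n,s,d)$ for the homogeneous parts of $\Phi_j^m$ around $\alpha$, through degree $nd$.

Since $f(\alpha)\ne0$, power-series inversion gives such circuits for
$$S=\sum_j(x_j-\alpha_j)\frac{\partial_j(\Phi_j^m)}{m\,\Phi_j^m}=\sum_j(x_j-\alpha_j)\frac{\partial_jh}{h}.$$
Normalize $h(\alpha)=1$. By Euler's identity, the homogeneous parts of $h$ around $\alpha$ satisfy
$$h_0=1,\qquad k\,h_k=\sum_{l=1}^kS_l\,h_{k-l}.$$
Summing through degree $nd$ gives a circuit for $h$.

The algorithm uses only rank computations, bivariate factorization [13] and these circuit constructions. All numbers involved have bit size $\mathrm{poly}(n,\beta,s^{d^2})$. This proves Theorem 2. ∎

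## References

1. K. Belabas, M. van Hoeij, J. Klüners, A. Steel. Factoring polynomials over global fields. *J. Théor. Nombres Bordeaux*, 2009.
2. V. Bhargava, S. Saraf, I. Volkovich. Deterministic factorization of sparse polynomials with bounded individual degree. *J. ACM*, 2020.
3. S. Bhattacharjee, M. Kumar, V. Ramanathan, R. Saptharishi, S. Saraf. Deterministic factorization of constant-depth algebraic circuits in subexponential time. 2025.
4. S. Bhattacharjee, M. Kumar, S. Rai, V. Ramanathan, R. Saptharishi, S. Saraf. Closure under factoring from a result of Furstenberg. 2025.
5. S. Bhattacharjee, M. Kumar, S. Rai, V. Ramanathan, R. Saptharishi, S. Saraf. Deterministic factorization of constant depth circuits from whitebox PIT. arXiv, November 2026.
6. S. Bhattacharjee, R. Kothary, S. Rai, S. Saraf. Deterministic algorithms for low individual degree factors of sparse polynomials. arXiv:2606.27293.
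7. Y. Cao, X.-S. Gao, Q.-L. Huang, J. Nie. Irreducibility testing of sparse polynomials over integers is NP-hard and probabilistic polynomial time. arXiv:2610.37179.
8. A. Chuyoon, A. Shpilka. On factorization of sparse polynomials of bounded individual degree. *CCC*, 2026; arXiv:2603.07589.
9. A. Chuyoon, A. Shpilka. Factoring products of sparse irreducibles of bounded individual degree via rational interpolation. ECCC TR26-108.
10. P. Dutta, A. Sinhababu, T. Thierauf. Derandomizing multivariate polynomial factoring for low degree factors. *RANDOM*, 2024.
11. M. Forbes. Deterministic divisibility testing via shifted partial derivatives. *FOCS*, 2015.
12. J. von zur Gathen, E. Kaltofen. Factoring sparse multivariate polynomials. *J. Comput. Syst. Sci.*, 1985.
13. E. Kaltofen. Polynomial-time reductions from multivariate to bi- and univariate integral polynomial factorization. *SIAM J. Comput.*, 1985. (Combined with the univariate algorithm of Lenstra, Lenstra and Lovász, *Math. Ann.*, 1982.)
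14. A. Klivans, D. Spielman. Randomness efficient identity testing of multivariate polynomials. *STOC*, 2001.
15. M. Kumar, V. Ramanathan, R. Saptharishi. Deterministic algorithms for low degree factors of constant depth circuits. *SODA*, 2024.
16. I. Nahshon, A. Shpilka. A new bound on cofactors of sparse polynomials. arXiv:2308.03885.
17. W. Ruppert. Reduzibilität ebener Kurven. *J. Reine Angew. Math.*, 1986.
18. A. Shpilka, I. Volkovich. On the relation between polynomial identity testing and finding variable disjoint factors. *ICALP*, 2010.
19. I. Volkovich. On some computations on sparse polynomials. *RANDOM*, 2017.
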